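\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Ga}{\mathbf{G}_{\mathrm{a}}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
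\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\De}{\mathsf{D}}
\newcommand{\DM}{\mathsf{DM}^{\mathrm{syn}}}
\newcommand{\Gau}{\mathsf{G}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\MS}{\mathsf{MS}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Sm}{\mathsf{Sm}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Zs}{\ZZ_p^{\syn}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\LSym}{LSym}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Rigidity for syntomic motives}
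\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analog of the Suslin--Voevodsky rigidity theorem at the residue characteristic. Over any $F$-finite base, possibly singular or of mixed characteristic, prismatic $F$-gauges are equivalent to those complete modules over syntomic cohomology in $\bP^1$-motivic spectra that satisfy the K\"unneth formula for the affine line. Perfect $F$-gauges correspond exactly to dualizable modules. Over a quasisyntomic base we also compute the mapping spectra between generators of the whole module category.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{rigidity theorem} of Suslin--Voevodsky \cite{SV96} determines \'etale motives with torsion coefficients. In its relative form \cite{Ayo14,CD16}, it says that for $n$ invertible on a noetherian scheme $S$, \'etale motives over $S$ with $\ZZ/n$-coefficients are the same as complexes of \'etale $\ZZ/n$-sheaves on $S$. At the characteristic, $\bA^1$-homotopy theory has no such theorem: the Artin--Schreier sequence forces every $p$-adic \'etale motive over an $\FF_p$-scheme to vanish.

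Both sides of a $p$-adic rigidity theorem now have natural candidates. On the motivic side, Annala--Hoyois--Iwasa \cite{AHI23} defined the category $\MS_S$ of motivic spectra without $\bA^1$-invariance. Tang \cite{Tan26} constructed Gysin maps in it, and these yield Atiyah duality \cite{AHI24}. On the other side, the role of \'etale sheaves is played by the \emph{prismatic $F$-gauges} of Drinfeld and Bhatt--Lurie \cite{Dri24,Bha22}, the quasicoherent complexes on the syntomification $S^\syn$. In \cite[Example 4.7]{Tan26}, dualizable $F$-gauges are shown to give motivic spectra, and the same is expected of all $F$-gauges. We prove that this passage loses no information, and we determine its image.

\subsection{The rigidity theorem}
Fix a prime $p$. We call a derived $\ZZ_{(p)}$-scheme $S$ \emph{$F$-finite} if the Frobenius of $\pi_0\cO_S/p$ is finite. Examples are the schemes of finite type over $\ZZ_p$, over a perfect field of characteristic $p$, or over a perfectoid ring.

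Let $\Zs\in\MS_S$ be the ring spectrum representing the syntomic cohomology of $p$-completions. The category of \emph{syntomic motives} is
$$\DM(S)=\Mod_{\Zs}(\MS_S)^\wedge_{(p,v_1)};$$
see Definition \ref{definition-dm}. Write $\one$ for its unit, $M(X)$ for the motive of $X\in\Sm_S$, and $E^X$ for the internal Hom from $M(X)$ to $E$.

Over $\FF_p$ the class $v_1$ is zero, so the completion is just $p$-completion. For $S$ smooth over a perfect field of characteristic $p$, the spectrum $\Zs$ represents $p$-adic \'etale motivic cohomology \cite{GL00,BMS19}. Moreover, syntomic motives always satisfy \'etale descent (Proposition \ref{etale-descent}). They are thus the $p$-adic counterpart of the \'etale motives in the classical theorem. The counterpart of $\bA^1$-invariance is the following.

\begin{definition}\label{definition-kunneth}
A syntomic motive $E$ is \emph{$\bA^1$-K\"unneth} if the canonical map $E\otimes\one^{\bA^1}\to E^{\bA^1}$ is an isomorphism.
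\end{definition}

For \'etale cohomology with coefficients invertible on $S$ one has $\one^{\bA^1}=\one$, and the same condition is exactly $\bA^1$-invariance.

\begin{theorem}[Theorem \ref{rigidity}, Corollary \ref{dualizable}]\label{main}
Let $S$ be a qcqs $F$-finite derived $\ZZ_{(p)}$-scheme. There is a fully faithful, colimit-preserving, symmetric monoidal functor
$$\Phi\colon\De(S^\syn)\to\DM(S),\qquad \Map(M(X),\Phi(G)(n))=\RG(X^\syn,G\{n\}).$$
Its essential image consists exactly of the $\bA^1$-K\"unneth motives. It restricts to an equivalence between $\Perf(S^\syn)$ and the dualizable objects of $\DM(S)$.
\end{theorem}

So $F$-gauges, with their tensor product and all their Ext groups, can be defined from syntomic cohomology alone, without Frobenius, filtrations or stacks.

\begin{remark}
The K\"unneth condition cannot be omitted. If $M(\bA^1)$ satisfied it, then $M(\bA^1)$ would be dualizable. This fails whenever $S$ has a point of characteristic $p$, since the Hodge cohomology of $\bA^1$ is infinite-dimensional.
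\end{remark}

\begin{remark}
Inverting $v_1$ in mod $p$ syntomic cohomology gives the \'etale cohomology of the generic fiber \cite{BM23}, which is the domain of the classical theorem. We do not discuss how the two parts are glued. Nor do we treat sphere coefficients, for which the prime-to-$p$ theorem is due to Bachmann \cite{Bac21}.
\end{remark}

\subsection{Arbitrary syntomic motives}
Two further results concern all of $\DM(S)$. The first says that an action of syntomic cohomology on a cohomology theory forces that theory to take values in $F$-gauges.

\begin{theorem}[Theorem \ref{lifting}]\label{lifting-intro}
Let $S$ be affine and $F$-finite, and let $\cH_S\in\MS_S\otimes\De(\ZZ_p^{\mathrm{Syn}})$ be the ring spectrum that sends a smooth $S$-scheme to its cohomology $F$-gauge over $\ZZ_p$. Taking global sections is an equivalence
$$\Mod_{\cH_S}\bigl(\MS_S\otimes\De(\ZZ_p^{\mathrm{Syn}})\bigr)\simeq\DM(S).$$
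\end{theorem}

The second extends Atiyah duality to open subschemes.

\begin{theorem}[Theorem \ref{morphisms}]\label{morphisms-intro}
Let $S$ be $F$-finite and $p$-quasisyntomic. Let $P$ be smooth and projective over $S$ of relative dimension $d$, and let $j\colon U\to P$ be a quasicompact open immersion. For $X\in\Sm_S$ and $n\in\ZZ$,
$$\Map(M(X),M(U)(n))=\lim_m\RG_\et\bigl(X\times_SP,\ j_!\,\ZZ/p^m(n+d)\bigr)[2d].$$
The motives $M(U)(n)$ generate $\DM(S)$.
\end{theorem}

\subsection{Applications}
We record some consequences. Let $\cE$ be any elliptic curve over $\ZZ_{(p)}$ with supersingular reduction.
\begin{enumerate}
\item Over an affine $F$-finite base, the motive of every smooth projective scheme lies in the localizing subcategory of $\DM(S)$ generated by the twists of the powers of $\cE$ (Corollary \ref{dualizable}).
\item Tensor products of the usual $p$-adic cohomology spectra are computed by fiber products over $S^\syn$. Over a perfect field, crystalline cohomology is an idempotent $\Zs$-algebra and Hodge cohomology is a dualizable $\Zs$-module (Corollary \ref{cooperations}).
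\item Over an algebraically closed field $k$ of characteristic $p$, the homology of the affine line is $\ZZ_p\oplus(1+\mathfrak{m})^\wedge_p$, where $1+\mathfrak{m}$ is the group of algebraic power series over $k$ with constant term $1$ (Example \ref{affine-line}).
\end{enumerate}

\subsection{Earlier work}
The closest precedent is due to Carmeli--Feng \cite{CF25}. Over a finite field, they show that $F$-gauges are generated by the cohomology of smooth projective varieties, and thereby relate $F$-gauges to the syntomic modules generated by such varieties. We claim no novelty for the full faithfulness of $\Phi$ over a finite field, nor for the idea of reaching the Hodge point with a supersingular elliptic curve. As far as we know, the comparison over $\ZZ_p$ and over a general base is new. So are the K\"unneth criterion and Theorems \ref{lifting-intro} and \ref{morphisms-intro}, even over $\FF_p$.

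The method of comparing module categories by duality and the K\"unneth formula goes back to Cisinski--D\'eglise \cite{CD12}. Kipp \cite{Kip26} constructed a realization functor from motivic spectra to solid $F$-gauges, and Zhang \cite{Zha26} showed that it respects the six operations. Recent results on rigidity and on the affine line without $\bA^1$-invariance \cite{Che26,Bur26} obtain $\bA^1$-invariance away from the residue characteristics. Through Park's equivalence $\MS\simeq\mathsf{logSH}$ \cite{Par26}, our theorems can also be read as statements about logarithmic motives.

\subsection{Notation and convention}
\begin{enumerate}
\item Categories are $\infty$-categories and rings are animated. Schemes are derived, qcqs and over $\ZZ_{(p)}$. All functors and quotients are derived, except in the expression $\pi_0R/p$.
\item $\De(-)$ denotes quasicoherent complexes, and a \emph{sheaf} on a stack is a discrete quasicoherent complex. $\Map$ is the mapping spectrum.
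\item $\MS_S$ is the Nisnevich version of motivic spectra. The Tate twist $(1)$ is $\Sigma_{\bP^1}[-2]$. The objects $\Sigma^\infty X_+(n)$, for $X\in\Sm_S$ and $n\in\ZZ$, are compact generators.
\item A \emph{geometric stack} is an fpqc stack with affine diagonal that has a faithfully flat cover by an affine scheme.
\item We use Atiyah duality in the following form \cite[Theorem 1.1]{AHI24}: if $f\colon P\to S$ is smooth and projective, then $\Sigma^\infty P_+$ is dualizable and $f_\sharp=f_*\Sigma^{\Omega_f}$.
\end{enumerate}

\section{Syntomic motivic spectra}

In this section we state what we use about syntomification and then define syntomic motives. Some supporting results on quasicoherent complexes are proved in Appendix \ref{appendix}, which depends only on \S\ref{recollection}.

\subsection{The syntomification}\label{recollection}
Write $\fS=\ZZ_p^{\mathrm{Syn}}$ for the syntomification of $\ZZ_p$ and $\fN$ for its filtered prismatization. The facts below are from \cite{Dri24} and \cite[\S\S2, 4--6]{Bha22}. For (S1)--(S3) see in particular \cite[\S\S6.2, 6.5]{Bha22} or the summary in \cite[\S2.4]{Hau25}. For the Sen operator and Chern classes see \cite[\S\S3.5, 4.7, 7, 9]{BL22}, and for the derived setting see \cite[\S6]{GM24}.

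\begin{enumerate}[(S1)]
\item The stack $\fN$ contains two disjoint open copies of the prismatization of $\ZZ_p$, and $\fS$ is obtained by identifying them. The map $\fN\to\fS$ is an \'etale cover, and a complex on $\fS$ is a complex on $\fN$ with an identification of its two restrictions. There is a line bundle $\cO\{1\}$ on $\fS$ and a section $v_1$ of $\cO\{p-1\}/p$. Both $p$ and $v_1$ are nilpotent on every affine scheme over $\fS$. We write $\bar\fS$ and $\bar\fN$ for their vanishing loci, and we put $K=\cO/(p,v_1)\in\Perf(\fS)$.

\item The stack $\bar\fN$ is classical and geometric. It is the sum $D_\HT+D_\dR$ of two effective Cartier divisors in $\fN_{p=0}$. The two open copies meet it in $D_\HT\setminus D_\dR$ and $D_\dR\setminus D_\HT$; their common image is an open substack $\fU\subset\bar\fS$. There is an isomorphism $D_\HT\cong\bA^1/(\Ga^\sharp\rtimes\Gm)$, under which the $\cO\{n\}$ come from the characters of $\Gm$ and exhaust them.

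\item The two coordinate axes of the mod $p$ filtered prismatization of $\FF_p$, which is $\Spec(\FF_p[u,t]/(ut))/\Gm$, give faithfully flat affine maps
$$q_\HT\colon\bA^1/\Gm\to D_\HT,\qquad q_\dR\colon\bA^1/\Gm\to D_\dR.$$
Both send the origin to the same point $x_\Hod$ of $D_\HT\cap D_\dR$. Both send the open point to the same point $x_\dR$ of $\fU$. We view $x_\Hod$ and $x_\dR$ as maps $\Spec\FF_p\to\fS$.

\item Pullback along $x_\dR$ identifies $\De(\fU)$ with the category of $\FF_p$-complexes with an endomorphism $\Theta$ such that $\Theta^p-\Theta$ is locally nilpotent on cohomology. Global sections are given by $\fib(\Theta)$. The operator $\Theta$ obeys the Leibniz rule and acts by $n$ on $\cO\{n\}$.

\item There is an fpqc sheaf $\GG$ of $p$-nilpotent rings over $\fS$, with affine diagonal, such that $X^\syn(B)=X(\GG(B))$ for $\Spec B\to\fS$. The functor $X\mapsto X^\syn$ preserves open immersions, \'etale covers and finite \'etale covers. The syntomification $\GG^\flat$ of $\ZZ_{(p)}[y^{1/p^\infty}]$ is affine over $\fS$ and faithfully flat over $\GG$. For $x\in\{x_\Hod,x_\dR\}$ there is a ring map $\GG_x\to\Ga$, which is a $\Ga^\sharp$-gerbe.

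\item Let $\cH(X)\in\De(\fS)$ be the pushforward of $\cO_{X^\syn}$. The functor $\cH$ satisfies \'etale descent, smooth blowup excision and the projective bundle formula, with Chern classes lifting those of de Rham and Hodge cohomology. If $X$ is smooth over $\ZZ_{(p)}$, then $x_\dR^*\cH(X)=\RG_\dR(X_{\FF_p})$. In that case $q_\HT^*\cH(X)$ and $q_\dR^*\cH(X)$ are the Rees modules of the conjugate filtration $\Fil_\bullet$ and the Hodge filtration $\Fil^\bullet$. The operator $\Theta$ preserves $\Fil_\bullet$ and acts by $-i$ on its $i$th graded piece.

\item Put $\ZZ_p(n)(X)=\RG(X^\syn,\cO\{n\})$. If $X$ is $p$-quasisyntomic, this is the syntomic cohomology of \cite{BMS19}. It then lies in nonnegative cohomological degrees and vanishes for $n<0$.
\end{enumerate}

We also use that a representation of $\Ga^\sharp$ is a module with a locally nilpotent endomorphism, and that its cohomology is the fiber of this endomorphism.

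\subsection{Basic definitions}
Let $S$ be affine and $F$-finite. By Proposition \ref{affineness},
$$\De(S^\syn)=\Mod_{\cH(S)}(\De(\fS)),$$
and $X\mapsto\cH(X)$ is a symmetric monoidal functor from $\Sm_S^\op$ to this category.

\begin{construction}[theories with values in $F$-gauges]\label{gauge-valued}
By (S6) and the universal property of $\MS_S$, as in \cite[Construction 4.1]{Tan26}, the functor $\cH$ extends to an exact symmetric monoidal functor
$$\rho\colon(\MS_S^\omega)^\op\to\De(S^\syn),\qquad\rho(\one(-n))=\cO\{n\}.$$
We identify $\MS_S\otimes\De(\fS)$ with the category of exact functors $(\MS_S^\omega)^\op\to\De(\fS)$. Colimits and the action of $\De(\fS)$ are computed pointwise. We write $E(X)$ for $E(\Sigma^\infty X_+)$.

Forgetting the $\cH(S)$-module structure makes $\rho$ a lax symmetric monoidal functor to $\De(\fS)$, that is, a commutative algebra $\cH_S$ in $\MS_S\otimes\De(\fS)$. Let $\Gau_S$ be its category of modules. Extension of scalars is a colimit-preserving symmetric monoidal functor
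$$\Psi\colon\De(S^\syn)\to\Gau_S,\qquad\Psi(G)(N)=\rho(N)\otimes_{\cH(S)}G.$$
Its right adjoint is $E\mapsto E(S)$. Since $\Psi(G)(S)=G$, it is fully faithful.
\end{construction}

\begin{lemma}\label{projective-kunneth}
Let $Y$ be smooth over $\ZZ_{(p)}$. Then $\cH_S^{Y_S}=\cH_S\otimes\cH(Y)$. If $Y$ is also projective, then for $E\in\Gau_S$, $N\in\MS_S^\omega$ and $n\in\ZZ$ the action map
$$E(N)\otimes\cH(Y)\{n\}\to E\bigl(N\otimes\Sigma^\infty Y_{S+}(-n)\bigr)$$
is an isomorphism.
\end{lemma}

\begin{proof}
Put $N'=\Sigma^\infty Y_{S+}(-n)$. By the K\"unneth formula in Proposition \ref{affineness}, $\rho(N\otimes N')=\rho(N)\otimes\cH(Y)\{n\}$. Hence $\cH_S^{N'}=\cH_S\otimes\cH(Y)\{n\}$. If $Y$ is projective, then $N'$ is dualizable by Atiyah duality, so $E^{N'}=E\otimes_{\cH_S}\cH_S^{N'}$.
\end{proof}

\begin{definition}[syntomic motive]\label{definition-dm}
Let $\Gamma\colon\MS_S\otimes\De(\fS)\to\MS_S$ be the right adjoint of the canonical functor. Thus $\Map(N,\Gamma E)=\RG(\fS,E(N))$ for compact $N$. The \emph{syntomic spectrum} is the commutative algebra $\Zs=\Gamma\cH_S$. It represents the complexes $\ZZ_p(n)$ and is oriented by (S6). We obtain an adjunction
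$$\lambda\colon\Mod_{\Zs}(\MS_S)\rightleftarrows\Gau_S:\!\Gamma$$
with $\lambda$ symmetric monoidal. Put $K_S=\Gamma(\cH_S\otimes K)=\Zs/(p,v_1)$. The category $\DM(S)$ is the Bousfield localization of $\Mod_{\Zs}(\MS_S)$ at $K_S$, and its objects are called \emph{complete}.
\end{definition}

\begin{remark}\label{K-dualizable}
By Lemma \ref{projective-kunneth}, $\lambda(\Zs(n))=\cH_S\{n\}$. Since $\Gamma$ commutes with Tate twists, the counit $\lambda\Gamma\to\mathrm{id}$ is an isomorphism on these objects, hence on the thick subcategory they generate. This subcategory contains $\cH_S\otimes K$. So $K_S$ is dualizable and $\lambda K_S=\cH_S\otimes K$. The projection formula for dualizable objects then gives $K_S\otimes\Gamma E=\Gamma(K\otimes E)$ for $E\in\Gau_S$.
\end{remark}

\begin{remark}[general bases]\label{globalize}
These constructions commute with restriction along smooth maps of affine schemes. Such a restriction preserves completeness, because its left adjoint satisfies the projection formula. By Zariski descent we obtain $\Zs$ and $\DM(S)$ for every $F$-finite $S$. Restriction also commutes with $\otimes$ and $(-)^{\bA^1}$, so the $\bA^1$-K\"unneth condition is Zariski local on $S$.
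\end{remark}

\section{The comparison functor and its image}

In this section we prove Theorems \ref{main} and \ref{lifting-intro}. Fix an elliptic curve $\cE$ over $\ZZ_{(p)}$ with supersingular reduction. One is obtained by lifting a Weierstrass equation of a supersingular curve over $\FF_p$, and such a curve exists for every $p$ by Deuring's theorem.

\subsection{Generation}
The complex $\cH(\cE)$ is perfect by Atiyah duality. Use the unit and the first Chern class of the origin to define $V\in\Perf(\fS)$ by a cofiber sequence
$$\cO\oplus\cO\{-1\}[-2]\to\cH(\cE)\to V[-1].$$
By (S6), the fibers of $V$ at $x_\dR$ and $x_\Hod$ are the first de Rham and Hodge cohomology groups of $\cE_{\FF_p}$, placed in degree $0$. After a field extension, every field-valued point of $\fS$ factors through one of these two points. Hence $V$ is a vector bundle of rank $2$.

Supersingularity is used only to separate the two points by a section.

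\begin{lemma}\label{section}
For some $r\ge1$, the vector bundle $W=V^{\otimes2pr}\{pr\}$ has a section $w$ over $\bar\fS$ that is nonzero at $x_\dR$ and zero at $x_\Hod$.
\end{lemma}

\begin{proof}
Let $e$ span the conjugate line $\Fil_0\subset\mathrm{H}^1_\dR(\cE_{\FF_p})=x_\dR^*V$. Then $\Theta e=0$ by (S6). The Hasse invariant vanishes, so $e$ also spans the Hodge line $\Fil^1$. Let $\tau$ span $x_\dR^*\cO\{p\}$, so that $\Theta\tau=p\tau=0$. By (S4),
$$w_0=e^{\otimes2p}\otimes\tau$$
is a section of $V^{\otimes2p}\{p\}$ over $\fU$.

The line $\cO\{-1\}$ is the second cohomology of $\bP^1$, so it has degree $1$ for both filtrations. Thus $\tau$ has degree $-p$ for both, and
$$w_0\in\Fil_{-p}\cap\Fil^{p}.$$
In terms of Rees modules, this says the following. Along either $q_\HT$ or $q_\dR$, the pullback of $w_0$ extends over the origin of $\bA^1/\Gm$ and vanishes there to order $p$.

Let $D$ be one of the two components of $\bar\fN$, let $q$ be its cover, and let $D'$ be the other component. The map $q^*\cO_D(-D')\to\cO$ is an isomorphism on the open point. So it identifies its source with the ideal of functions vanishing to some order $a_D$ at the origin. Choose $r\ge1$ with $pr\ge a_D$ for both components.

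Consider $w_0^{\otimes r}$ as a section of $W\otimes\cO_D(-D')$ over $D\setminus D'$. By the choice of $r$, its pullback along $q$ extends to $\bA^1/\Gm$. Since $q$ is faithfully flat and $D\setminus D'\to D$ is affine, the section itself extends to $D$. The exact sequence
\begin{equation}\label{components}
0\to\cO_D(-D')\to\cO_{\bar\fN}\to\cO_{D'}\to0
\end{equation}
turns the extension into a section $w_D$ of $W$ over $\bar\fN$. It equals $w_0^{\otimes r}$ on $D\setminus D'$ and vanishes on $D'$.

The sum $w=w_{D_\HT}+w_{D_\dR}$ restricts to $w_0^{\otimes r}$ on both copies of $\fU$, so it descends to $\bar\fS$. It vanishes at $x_\Hod$, because this point lies on both components.
\end{proof}

\begin{theorem}[generation]\label{generation}
Let $G\in\De(\fS)$. If $\RG(\fS,G\otimes\cH(\cE)^{\otimes m}\{n\})=0$ for all $m\ge0$ and $n\in\ZZ$, then $G=0$.
\end{theorem}

\begin{proof}
The objects $K\otimes V^{\otimes m}\{n\}$ lie in the thick subcategory generated by the twists of the powers of $\cH(\cE)$. So the restriction $\bar G$ of $G$ to $\bar\fS$ satisfies
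$$\RG(\bar\fS,\bar G\otimes V^{\otimes m}\{n\})=0\qquad(m\ge0,\ n\in\ZZ).$$
With $w$ as in Lemma \ref{section}, put
$$T=\colim\bigl(\cO\xrightarrow{w}W\xrightarrow{w\otimes1}W^{\otimes2}\to\cdots\bigr),\qquad G'=\bar G\otimes T.$$
Then $x_\Hod^*T=0$, whereas $x_\dR^*T$ is a nonzero vector space. By Lemma \ref{cohomology-reduced}(2), $\RG(\bar\fS,G'\{n\})=0$ for all $n$.

Let $j_1,j_2\colon\fU\to\bar\fN$ be the two open immersions; they are affine. On $\bar\fN$, the map $G'\to j_{1*}j_1^*G'\oplus j_{2*}j_2^*G'$ is an isomorphism on both open copies, and both sides vanish over $x_\Hod$. By Lemma \ref{two-points} it is an isomorphism. The gluing in (S1) now gives
$$\RG(\fU,G'\{n\})=\RG(\bar\fS,G'\{n\})=0.$$
By (S4), $\Theta+n$ is invertible on $x_\dR^*G'$ for all $n$. So $\Theta^p-\Theta$ is both invertible and locally nilpotent on its cohomology, and $x_\dR^*G'=0$. As $x_\dR^*T\neq0$, we get $x_\dR^*G=0$, that is, $\bar G|_\fU=0$.

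Using the gluing again, $\RG(\bar\fN,\bar G\{n\})=\RG(\bar\fS,\bar G\{n\})=0$ for all $n$. Lemma \ref{cohomology-reduced}(3) gives $\bar G=0$, and then $G=0$ by Lemma \ref{two-points}.
\end{proof}

\subsection{Lifting to \texorpdfstring{$F$}{F}-gauges}

\begin{theorem}[lifting]\label{lifting}
For $S$ affine and $F$-finite, $\lambda$ and $\Gamma$ induce inverse symmetric monoidal equivalences between $\DM(S)$ and $\Gau_S$.
\end{theorem}

\begin{proof}
If $K_S\otimes M=0$, then $K\otimes\lambda M=0$ by Remark \ref{K-dualizable}, and so $\lambda M=0$ because $p$ and $v_1$ are locally nilpotent on $\fS$. Hence $\lambda$ factors through $\DM(S)$, and $\Gamma$ takes complete values. It remains to show that the unit is an isomorphism after tensoring with $K_S$, and that $\Gamma$ is conservative.

By Lemma \ref{cohomology-reduced}(2), the functor $\RG(\fS,K\otimes-)$ preserves colimits. Therefore $\Gamma(K\otimes-)\colon\MS_S\otimes\De(\fS)\to\MS_S$ is the tensor product of this functor with the identity of $\MS_S$. In particular it preserves colimits and is $\MS_S$-linear. So both sides of
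$$K_S\otimes M\to K_S\otimes\Gamma\lambda M=\Gamma(K\otimes\lambda M)$$
preserve colimits in $M$, and we may take $M=\Zs\otimes N$ with $N\in\MS_S$. The map is then $\Gamma(K\otimes\cH_S)\otimes N\to\Gamma(K\otimes\cH_S\otimes N)$, which is an isomorphism by linearity.

Now suppose $\Gamma E=0$, and let $N\in\MS_S^\omega$. Lemma \ref{projective-kunneth} gives
$$\RG\bigl(\fS,E(N)\otimes\cH(\cE)^{\otimes m}\{n\}\bigr)=\Map\bigl(N\otimes\Sigma^\infty\cE^m_{S+}(-n),\Gamma E\bigr)=0$$
for all $m$ and $n$. By Theorem \ref{generation}, $E(N)=0$. Thus $E=0$.
\end{proof}

\begin{construction}[comparison functor]\label{construction-phi}
For $S$ affine and $F$-finite, put
$$\Phi=\Gamma\Psi\colon\De(S^\syn)\to\DM(S).$$
By Construction \ref{gauge-valued} and Theorem \ref{lifting}, $\Phi$ is fully faithful, colimit-preserving and symmetric monoidal. By Proposition \ref{affineness}, $\Psi(G)(X)$ is the pushforward of $G|_{X^\syn}$ to $\fS$. This gives the formula for $\Map(M(X),\Phi(G)(n))$ in Theorem \ref{main}. The functor $\Phi$ commutes with restriction to affine opens. By Zariski descent it extends, with the same properties, to every $F$-finite $S$.
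\end{construction}

\subsection{Rigidity}
A \emph{chart} over an affine $S$ is a scheme $X=\{g=0\}\subset Y$, where $g$ is a function on $\bA^{m+1}_S$ and $Y\subset\bA^{m+1}_S$ is a principal open on which $\partial g/\partial y_{m+1}$ is invertible. Principal opens of charts are charts. By the local structure of \'etale maps, every smooth $S$-scheme is covered by charts. Hence, by Zariski descent, the twists of charts generate $\MS_S$. The next lemma is the neighborhood construction from the proof of \cite[\S3, Theorem 2.23]{MV99}.

\begin{lemma}\label{chart}
For a chart $X\subset Y$ there is an isomorphism of pointed Nisnevich sheaves $Y/(Y\setminus X)\cong X_+\wedge(\bA^1/\Gm)$.
\end{lemma}

\begin{proof}
The maps $(y_1,\dots,y_m,g)\colon Y\to\bA^m_S\times\bA^1$ and $X\times\bA^1\to\bA^m_S\times\bA^1$ are \'etale. Over $\bA^m_S\times0$, their fiber product is $X\times_{\bA^m_S}X$, in which the diagonal is open and closed. Remove the complement of this diagonal in $X\times_{\bA^m_S}X$ from the fiber product. The result is a Nisnevich neighborhood both of $X$ in $Y$ and of $X\times0$ in $X\times\bA^1$.
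\end{proof}

\begin{theorem}[rigidity]\label{rigidity}
Let $S$ be $F$-finite. A syntomic motive over $S$ lies in the essential image of $\Phi$ if and only if it is $\bA^1$-K\"unneth.
\end{theorem}

\begin{proof}
By Remark \ref{globalize} and the full faithfulness of $\Phi$, we may assume that $S$ is affine. We then work in $\Gau_S$. By Lemma \ref{projective-kunneth}, $E\in\Gau_S$ is $\bA^1$-K\"unneth if and only if
$$E(X)\otimes\cH(\bA^1)\to E(X\times\bA^1)$$
is an isomorphism for all $X\in\Sm_S$. This holds for $E=\Psi(G)$.

Conversely, let $E$ be $\bA^1$-K\"unneth, and let $C$ be the cofiber of the counit $\Psi(E(S))\to E$. Then $C$ is $\bA^1$-K\"unneth and $C(S)=0$. We must show that $C=0$. Fix $x\in\{x_\Hod,x_\dR\}$ and put
$$c(X)=x^*C(X),\qquad h(X)=x^*\cH(X).$$
These are complexes of $\FF_p$-vector spaces. The functor $c$ satisfies Nisnevich excision and is a module over $h$. By Lemmas \ref{two-points} and \ref{projective-kunneth}, it suffices to show that $c$ vanishes on charts.

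The map $\GG_x\to\Ga$ gives ring maps $\pi_0\cO(X)\to\mathrm{H}^0(h(X))$, natural in affine $X$. So functions on $X$ act on the cohomology of $c(X)$. They also act on the cohomology of
$$c_Z(X)=\fib\bigl(c(X)\to c(X\setminus Z)\bigr)$$
for a closed subset $Z$ with quasicompact complement.

Let $s$ be the coordinate on $\bA^1$, and put $h_0=\fib(h(\bA^1)\to h(\Gm))$. The cohomology of $h(\bA^1)$ is a free $\FF_p[s]$-module of rank $2$, by the Cartier isomorphism if $x=x_\dR$. The cohomology of $h(\Gm)$ is its localization at $s$. Hence $h_0\neq0$, and $s$ is locally nilpotent on the cohomology of $h_0$.

The map $c(X)\otimes h(Y)\to c(X\times Y)$ is an isomorphism for $Y=\bA^1$ by assumption, and for $Y=\bP^1$ by Lemma \ref{projective-kunneth}. By Mayer--Vietoris it is one for $Y=\Gm$. The complement of $Z\times0$ in $X\times\bA^1$ is the union of $(X\setminus Z)\times\bA^1$ and $X\times\Gm$, so we obtain
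\begin{equation}\label{supports}
c_{Z\times0}(X\times\bA^1)=c_Z(X)\otimes h_0.
\end{equation}

We claim that $c(X[1/f])=c(X)[1/f]$ for every function $f$ on an affine $X\in\Sm_S$. Take $Z=\{f=0\}$. By \eqref{supports}, $s$ is locally nilpotent on the cohomology of $c_{Z\times0}(X\times\bA^1)$. The automorphism $s\mapsto s+f$ of $X\times\bA^1$ preserves the closed subset $Z\times0$. So $s+f$ is locally nilpotent there too, and hence so is $f$. Since $h_0$ is a nonzero complex over a field, \eqref{supports} shows that $f$ is locally nilpotent on the cohomology of $c_Z(X)$. As $f$ is invertible on $c(X[1/f])$, the claim follows.

Now $c(\bA^n_S)=c(S)\otimes h(\bA^1)^{\otimes n}=0$. By the claim, $c$ vanishes on every principal open of $\bA^n_S$. For a chart $X\subset Y$, both $Y$ and $Y\setminus X$ are such opens. Lemma \ref{chart} and \eqref{supports} give
$$c(X)\otimes h_0=c_{X\times0}(X\times\bA^1)\cong c_X(Y)=0.$$
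Thus $c(X)=0$.
\end{proof}

\begin{corollary}\label{dualizable}
Let $S$ be $F$-finite. Then $\Phi$ identifies $\Perf(S^\syn)$ with the dualizable objects of $\DM(S)$. If $S$ is affine, the following subcategories of $\DM(S)$ coincide:
\begin{enumerate}
\item the $\bA^1$-K\"unneth motives;
\item the localizing subcategory generated by the dualizable motives;
\item the localizing subcategory generated by the $M(\cE_S^m)(n)$ for $m\ge0$, $n\in\ZZ$.
\end{enumerate}
\end{corollary}

\begin{proof}
A dualizable motive $E$ satisfies $E\otimes\one^X=E^X$ for all $X$. So $E$ and its dual lie in the image of $\Phi$ by Theorem \ref{rigidity}. The first assertion follows, since perfect complexes are the dualizable ones. As the image of $\Phi$ is localizing, we also get $(3)\subset(2)\subset(1)$.

By Theorem \ref{generation}, the duals of the $\cH(\cE^m)\{n\}$ generate $\De(\fS)$. Hence their pullbacks generate $\De(S^\syn)=\Mod_{\cH(S)}(\De(\fS))$. By Lemma \ref{projective-kunneth}, $\Phi$ sends these pullbacks to the $M(\cE_S^m)(-n)$. So $(1)\subset(3)$.
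\end{proof}

\section{Complements and applications}

In this section we compute some tensor products of cohomology spectra, prove \'etale descent, and describe the morphisms in $\DM(S)$. Throughout, $S$ is $F$-finite.

\subsection{Cooperations}
For an affine morphism $a\colon\cX\to S^\syn$, put $H_\cX=\Phi(a_*\cO)$. This algebra represents $X\mapsto\RG(X^\syn\times_{S^\syn}\cX,\cO\{n\})$ in weight $n$.

\begin{corollary}\label{cooperations}
For $\cX$ and $\cY$ affine over $S^\syn$, we have $H_\cX\otimes H_\cY=H_{\cX\times_{S^\syn}\cY}$ in $\DM(S)$. If $k$ is a perfect field of characteristic $p$, then the crystalline cohomology spectrum is an idempotent algebra in $\DM(k)$, and the Hodge cohomology spectrum is dualizable in $\DM(k)$.
\end{corollary}

\begin{proof}
The formula holds because $\Phi$ is symmetric monoidal. The stack $k^\syn$ is obtained from $\Spf(W(k)[u,t]/(ut-p))/\Gm$ by identifying the opens $\{u\ne0\}$ and $\{t\ne0\}$ \cite[\S4]{Bha22}. Up to a Frobenius twist, crystalline cohomology is $H_\cX$ for the resulting affine open immersion $\cX=\Spf W(k)\to k^\syn$. Here $\cX\times_{k^\syn}\cX=\cX$. Hodge cohomology is $H_\cX$ for $\cX=\{u=t=0\}$, whose structure sheaf is a Koszul complex and hence perfect.
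\end{proof}

\subsection{\'Etale descent}

\begin{proposition}\label{etale-descent}
Every syntomic motive satisfies \'etale descent.
\end{proposition}

\begin{proof}
Given Nisnevich descent, it suffices to treat a finite \'etale cover $f\colon T'\to T$ of an affine $T\in\Sm_S$ \cite[Theorem B.7.6.1]{SAG}. By restriction we may assume $T=S$.

The algebra $A=f_*\cO\in\De(S^\syn)$ is finite \'etale and faithfully flat. So $I=\fib(\cO\to A)$ equals $Q[-1]$ for a vector bundle $Q$. The map $I^{\otimes m}\otimes K\to K$ is a class in $\mathrm{H}^m(S^\syn,(Q^\vee)^{\otimes m}\otimes K^\vee\otimes K)$. For large $m$ this group is zero, by the amplitude bounds in Lemma \ref{cohomology-reduced}(2) and Proposition \ref{affineness}.

The fiber of the map from $\cO$ to the $(m-1)$st partial totalization of $A^{\otimes\bullet+1}$ is $I^{\otimes m}$. Hence, for $E\in\DM(S)$, the map $E\to\mathrm{Tot}(E\otimes\Phi(A)^{\otimes\bullet+1})$ is an isomorphism after tensoring with $K_S$. By completeness it is an isomorphism. Finally, $\Phi(A)=\one^{T'}$ and $M(T')$ is dualizable. So the cosimplicial object is the value of $E^{(-)}$ on the \v Cech nerve of $f$.
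\end{proof}

\subsection{Motives of open subschemes}
We view $\ZZ/p^m(n)=\ZZ_p(n)/p^m$ as a complex on the small \'etale site of each smooth $S$-scheme. The functor $j_!$ is restriction to the open subscheme followed by extension by zero.

\begin{theorem}\label{morphisms}
Assume that $S$ is also $p$-quasisyntomic. Let $f\colon P\to S$ be smooth and projective of relative dimension $d$, and let $j\colon U\to P$ be a quasicompact open immersion. For $X\in\Sm_S$ and $n\in\ZZ$,
$$\Map(M(X),M(U)(n))=\lim_m\RG_\et\bigl(X\times_SP,\ j_!\,\ZZ/p^m(n+d)\bigr)[2d].$$
The motives $M(U)(n)$ with $U$ open in a projective space generate $\DM(S)$.
\end{theorem}

\begin{proof}
Recall that $\MS_P$ is a localization of the category of lax symmetric $\bP^1$-spectra in Nisnevich sheaves of spectra \cite{AI22,AHI23}. A lax spectrum $(A_i)$ is local if each $A_i$ satisfies smooth blowup excision and the maps $A_i\to\Omega_{\bP^1}A_{i+1}$ are isomorphisms.

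Let $A\in\MS_P$ be a Tate twist of $\Zs/p^m$. By (S6) and (S7), its terms $A_i$ are torsion \'etale sheaves that are cohomologically bounded below. The object $\Sigma^\infty U_+\otimes A$ is the localization of the lax spectrum $(U_+\otimes A_i)$. We show that this lax spectrum is already local.

On the small Nisnevich site of $T\in\Sm_P$, the sheaf $U_+\otimes A_i$ is the extension by zero from $T\times_PU$. It maps to the sheaf $T'\mapsto\RG_\et(T',j_!A_i)$. This map is an isomorphism on the henselian stalks at points over $U$. At the other points both stalks vanish, because the \'etale cohomology of a henselian local scheme is that of its closed point. Both sheaves are bounded below, so
$$(U_+\otimes A_i)(T)=\RG_\et(T,j_!A_i).$$
For a proper map $\pi$ in $\Sm_P$, proper base change gives $\pi_*j_!A_i=j_!\pi_*A_i$. Apply this to $\bP^1_T\to T$ and to the maps of a blowup square. The conditions for locality of $(U_+\otimes A_i)$ then follow by applying $j_!$ to those for $(A_i)$.

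Let $N=\Zs\otimes\Sigma^\infty U_+\in\MS_S$, without completion. The projection formula, Atiyah duality and the Thom isomorphism \cite[\S6]{AHI23} give
$$N/p^m=f_\sharp(\Sigma^\infty U_+\otimes\Zs/p^m)=f_*\bigl(\Sigma^\infty U_+\otimes\Zs/p^m(d)[2d]\bigr).$$
So the displayed formula holds with the $p$-completion $N^\wedge_p$ in place of $M(U)$.

By (S7), $N/p$ has no sections in weights $n<-d$. Hence the inverse limit of its twists along $v_1$ is zero, and $N/p=\lim_aN/(p,v_1^a)$. Each term of this limit is complete. So $N/p$ and $N^\wedge_p$ are complete, and $N^\wedge_p=M(U)$.

For the last assertion we may assume that $S$ is affine. The pointed projective line is a retract of $\bA^1/\Gm$ in $\MS_S$ \cite[Proposition 2.19]{Tan26}. By Lemma \ref{chart}, the motive of a chart $X\subset Y$ is therefore, up to twist and shift, a retract of $M(Y)/M(Y\setminus X)$. Both $Y$ and $Y\setminus X$ are open in a projective space.
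\end{proof}

\begin{example}[the affine line]\label{affine-line}
Let $k$ be algebraically closed of characteristic $p$, and take $\bA^1\subset\bP^1$ over $k$. On smooth $k$-schemes, $\ZZ/p^m(1)=(\Gm/p^m)[-1]$. We have $\RG_\et(\bP^1,\Gm/p^m)=\ZZ/p^m[-1]$. The stalk of $\Gm/p^m$ at $\infty$ is $(1+\mathfrak{m})/p^m$, where $\mathfrak{m}$ is the maximal ideal of the henselian local ring at $\infty$, that is, of the ring of algebraic power series. Theorem \ref{morphisms} gives
$$\Map(\one,M(\bA^1))\cong\ZZ_p\oplus(1+\mathfrak{m})^\wedge_p,$$
concentrated in degree $0$.
\end{example}

\appendix

\section{Quasicoherent complexes on syntomifications}\label{appendix}

In this appendix we prove the finiteness statements used above. Related affineness results are in \cite{BL22b,Sah26}; we give proofs in the form that we need.

The derived category of a geometric stack $\cY$ is left complete. The cohomology of a sheaf on $\cY$ is computed by a \v Cech complex, so it commutes with filtered colimits and flat base change. Let $\cd(\cY)$ be the supremum of the degrees in which a sheaf on $\cY$ has nonzero cohomology. If $\cd(\cY)$ is finite, then $\RG(\cY,-)$ has amplitude at most $\cd(\cY)$ on all complexes and preserves colimits, and the hypercohomology spectral sequence converges.

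\subsection{The absolute case}

\begin{lemma}\label{two-points}
Let $\cY\to\fS$ be a map of prestacks. A complex on $\cY$ that vanishes on the fibers over $x_\Hod$ and $x_\dR$ is zero.
\end{lemma}

\begin{proof}
We may assume that $\cY$ is affine and, by (S1), that it maps to $\bar\fN$. By \eqref{components} we may assume that it maps to one component. By (S3) and flat descent we may assume that this map factors through $\bA^1$, with coordinate $z$. The complex then vanishes modulo $z$ and after inverting $z$, so it is zero.
\end{proof}

\begin{lemma}\label{cohomology-reduced}\leavevmode
\begin{enumerate}
\item Let $\cF$ be a sheaf on $\bar\fN$ that vanishes outside $D_\HT$. Then $\mathrm{H}^i(\bar\fN,\cF)=0$ for $i>1$. If $\cF\neq0$, then $\mathrm{H}^0(\bar\fN,\cF\{n\})\neq0$ for some $n$.
\item We have $\cd(\bar\fN)\le2$. The functor $\RG(\bar\fS,-)$ preserves colimits and has finite amplitude.
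\item If $G\in\De(\bar\fN)$ vanishes outside $D_\HT$ and $\RG(\bar\fN,G\{n\})=0$ for all $n$, then $G=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The sheaf $\cF$ is a filtered union of finite extensions of sheaves on $D_\HT$. If it is nonzero, it has a nonzero subsheaf living on $D_\HT$. So we may assume that $\cF$ is a sheaf on $D_\HT$. By (S2), $D_\HT$ is affine over $\mathrm{B}(\Ga^\sharp\rtimes\Gm)$. The group $\Ga^\sharp$ has cohomological dimension $1$, and its nonzero representations have nonzero invariants. Representations of $\Gm$ are sums of characters. Both assertions follow.

(2) Let $j$ be the affine open immersion of $\bar\fN\setminus D_\HT\cong\fU$. For any sheaf $\cF$, part (1) applies to the kernel and cokernel of $\cF\to j_*j^*\cF$. Also $\cd(\fU)\le1$ by (S4). Hence $\cd(\bar\fN)\le2$. Finally, $\RG(\bar\fS,-)$ is the fiber of a map $\RG(\bar\fN,-)\to\RG(\fU,-)$ by (S1).

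(3) By (1) and (2), the hypercohomology spectral sequence of $G\{n\}$ converges and degenerates. So no twist of a cohomology sheaf of $G$ has a nonzero section, and (1) gives $G=0$.
\end{proof}

\subsection{The relative case}
Call a map $f\colon\cX\to\cY$ of prestacks \emph{$0$-affine} if, for every $\Spec B\to\cY$, the functor $\RG(\cX_B,-)$ is conservative and preserves colimits. Preservation of colimits implies the projection formula over $B$, and hence compatibility with base change in $B$. So $f_*$ commutes with every base change, and the Barr--Beck theorem gives $\De(\cX)=\Mod_{f_*\cO}(\De(\cY))$. Affine maps are $0$-affine, and $0$-affine maps are stable under composition and base change.

\begin{proposition}\label{affineness}
Let $S$ be affine and $F$-finite. Then $S^\syn\to\fS$ is $0$-affine, and its pushforward has finite amplitude. Consequently $\De(S^\syn)=\Mod_{\cH(S)}(\De(\fS))$. For $F$-finite $S$-schemes $X$ and $Y$,
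$$\cH(X\times_SY)=\cH(X)\otimes_{\cH(S)}\cH(Y).$$
\end{proposition}

\begin{proof}
\emph{The affine line.} For $\Spec B\to\fS$, the stack $\GG_B$ is geometric by (S5). We claim that $\cd(\GG_B)\le2$. Sheaves on $\GG_B$ come from $\GG_{\pi_0B}$, so we may take $B$ discrete. We may pass to a faithfully flat extension of $B$. By filtering sheaves, we may also pass to the classical quotients by finitely many ideals whose product is nilpotent. By (S1)--(S3) we may therefore assume that $\Spec B\to\fS$ factors through one of the two axes $\bA^1$, with coordinate $z$.

Over $B/z$ and over $B[1/z]$, the stack $\GG$ is a $\Ga^\sharp$-gerbe over an affine scheme. So it has cohomological dimension at most $1$ there. The same bound follows for $z$-power torsion sheaves. Considering the kernel and cokernel of $\cF\to\cF[1/z]$ proves the claim.

Thus $\RG(\GG_B,-)$ preserves colimits and commutes with base change, for every $B$. Suppose $\RG(\GG_B,G)=0$. To prove $G=0$ we may assume, by Lemma \ref{two-points}, that $B$ lies over $x_\Hod$ or $x_\dR$. The pushforward of $G$ along the gerbe $\GG_B\to\bA^1_B$ is then zero. Flat locally, this pushforward is the fiber of an endomorphism of the underlying complex that is locally nilpotent on cohomology. So $G=0$, and $\GG\to\fS$ is $0$-affine.

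\emph{Surjections.} Let $R\to R'$ be surjective on $\pi_0$. It is a transfinite composite of pushouts of the maps $\LSym(\ZZ[i])\to\ZZ$ with $i\ge0$. On syntomifications, such a map induces the zero section $\fS\to\Omega^i\GG$. This is affine because $\GG$ has affine diagonal. Hence $R'^\syn\to R^\syn$ is affine.

\emph{The general case.} Let $S=\Spec R$. Choose $y_1,\dots,y_n$ that generate $\pi_0R/p$ over its subring of $p$th powers, and put
$$R'=R\otimes_{\ZZ[y_1,\dots,y_n]}\ZZ[y_1^{1/p^\infty},\dots,y_n^{1/p^\infty}].$$
Then $\pi_0R'/p$ is semiperfect. So the $p$-completion of $R'$ is a quotient of the $p$-completion of a ring $\ZZ_{(p)}[z_\alpha^{1/p^\infty}]$, on some set of variables. Syntomification depends only on the $p$-completion. By the previous step, $R'^\syn$ is affine over a product of copies of $\GG^\flat$, and hence over $\fS$.

On the other hand, $R'^\syn=S^\syn\times_{\GG^n}(\GG^\flat)^n$. By flat descent, $S^\syn\to\GG^n$ is affine. So $S^\syn\to\fS$ is $0$-affine, and its pushforward has amplitude at most $2n$.

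\emph{The K\"unneth formula.} By Zariski descent we may assume that $X$ and $Y$ are affine. The map $X^\syn\to S^\syn$ factors through its graph in $X^\syn\times_\fS S^\syn$. The graph is affine by the step on surjections, and the projection is $0$-affine. So $X^\syn\to S^\syn$ is $0$-affine, and its pushforward commutes with pullback along $Y^\syn\to S^\syn$. In terms of modules, this pullback is $-\otimes_{\cH(S)}\cH(Y)$.
\end{proof}

\end{document}
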